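# The curvature problem for infinitesimal deformations of dg categories

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every infinitesimal curved deformation of a smooth and proper dg category, over any field, is Morita equivalent to an uncurved one. The deformation functor of such a category is a formal moduli problem governed by its Hochschild complex. In positive characteristic the same holds for every dg algebra with bounded above cohomology. In characteristic zero it fails for a three-dimensional algebra. The main step is a theorem with no finiteness hypothesis: a presentable stable category over an artinian ring has a compact generator as soon as its special fibre has one.

## 1. Introduction

Let k be a field. An *artinian ring* is a connective E∞-ring R such that π₀R is artinian local with residue field k and ⊕πₙR has finite length. We call R *strict* if it is represented by a commutative dg ring in nonnegative homological degrees, with x²=0 for odd x. Ordinary and animated artinian rings are strict, including those of mixed characteristic. If char k=0, all artinian rings are strict.

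For a dg k-algebra A, let CatDef_A(R) be the space of presentable R-linear stable ∞-categories 𝒞 with an equivalence 𝒞⊗_R k ≃ D(A). A *Morita deformation* is one in which 𝒞 has a compact generator, so that 𝒞 is the derived category of an R-algebra.

One expects the Hochschild complex to govern these deformations. However, its Maurer–Cartan elements describe *curved* A∞-algebras. The *curvature problem* asks when the curvature can be removed by changing the generator.

### Previous results

Call A *bounded above* if Hⁿ(A)=0 for n≫0.

- A bijection between HH²(A) and first-order Morita deformations was announced for bounded above A in [GK]. Keller and Lowen [KL] proved injectivity for such A. They showed that surjectivity fails for general dg algebras.
- Lurie [DAGX, §5.3], [SAG, §16.6] constructed a 0-truncated map from CatDef_A to the formal moduli problem attached to the Hochschild complex. He showed that it is an equivalence on compactly generated deformations if A is bounded above and D(A) is generated by compact objects with no self-extensions in degrees ≥2.
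- Lowen and Van den Bergh [LV2], and Blanc, Katzarkov and Pandit [BKP], solved the problem over k[[t]] for bounded above A. Over k[t]/tⁿ, [LV2] treats the deformations that extend one order further. Deformations of schemes are treated in [LV1].
- Other solutions change the objects being deformed. Genovese, Lowen, Symons and Van den Bergh [GLSV] identify HHⁿ, for n≥2, with deformations of a category with a bounded t-structure. Iwanari [Iw] obtains the full formal moduli problem from presentable categories with complete t-structures. Lehmann and Lowen [Le, LL] use curved algebras and categorical extensions. These results do not produce a compact generator in a deformation of D(A).

Recent work therefore still replaces CatDef by an approximating formal moduli problem [Mo, Ku]. To my knowledge the infinitesimal problem was open even for smooth and proper algebras at first order.

### New results

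**Theorem A.** *Let R be a strict artinian ring and 𝒞 a presentable R-linear stable ∞-category. If 𝒞⊗_R k has a compact generator, then so does 𝒞.*

Consider the following condition on A.

**(T)** If M and N are right and left A-modules with bounded above cohomology, then the derived tensor product M⊗_A N has bounded above cohomology.

Every smooth A satisfies (T), since M⊗_A N then lies in the thick subcategory generated by M⊗_k N.

**Theorem B.** *Let A be bounded above. Assume that char k>0, or that A is smooth, or more generally that A satisfies (T).*

1. *CatDef_A is a formal moduli problem. Precisely, let R=R₀×_{R₀₁}R₁ be a pullback square of strict artinian rings whose maps are surjective on π₀. Then*

   CatDef_A(R) ≃ CatDef_A(R₀) ×_{CatDef_A(R₀₁)} CatDef_A(R₁).

2. *Let R be a finite-dimensional connective commutative dg k-algebra with nilpotent augmentation ideal. Every curved A∞-deformation of A over R has an uncurved finite twisted complex whose reduction generates D(A). Thus it is Morita equivalent to an uncurved deformation.*

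**Corollary.** *Under these hypotheses, and in particular for smooth and proper A over any field, the following hold.*

- *Lurie's comparison map is an equivalence on animated artinian k-algebras.*
- *For n≥2, HHⁿ(A) is in bijection with the equivalence classes of Morita deformations over k⊕k[n−2].*
- *The only obstruction to extending a Morita deformation along a small extension of ordinary artinian rings lies in HH³(A). This includes mixed characteristic.*

Indeed, a 0-truncated map of formal moduli problems is an equivalence on tangent spectra, and hence an equivalence. By Theorem A all deformations are Morita deformations. For the last statement, write a small extension of R as R×_{k⊕k[1]}k.

The extra hypothesis in characteristic zero cannot be dropped.

**Theorem C.** *Let char k=0. Let A=k⊕kx⊕ky, with x and y of cohomological degrees 2 and 3, with zero differential and (x,y)²=0. Both assertions of Theorem B fail for A, already over the dual numbers.*

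### Method

We pass from R to k by adjoining variables to kill cycles, following Tate, and then descend a compact generator one variable at a time. In characteristic p the variables can be truncated, so every step is finite and descent is easy.

In characteristic zero the difficult step is Q[ε]→Q with ε odd. The relation ∂t−t∂=1 of the Weyl algebra rules out a finite truncation, and this is the source of Theorem C. Section 3 handles this step differently. We build objects that are compact up to an error term, and then absorb the error into the object itself.

From now on we use homological degrees, except in §7. *Almost connective* means that πₙ=0 for n≪0. Tensor products and Hom are derived. We write 𝒞_T=𝒞⊗_R T, and i\*: 𝒞⇄𝒞_k : i_\* for reduction and its right adjoint.

## 2. Compact morphisms and cells

We use the following standard facts; see [Ef, §2]. A presentable stable category 𝒟 is *dualizable* if colim: Ind(𝒟)→𝒟 has a left adjoint Ŷ. Equivalently, 𝒟 satisfies (AB6): products distribute over filtered colimits. Compactly generated categories are dualizable. A morphism X→X′ is *compact* if it lifts to ŶX′.

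**(C1)** Compact morphisms form an ideal. Each is a composite of two compact morphisms, through an ω₁-compact object. If ŶX="colim" X_a, then all X_a→X are compact. Every nonzero object receives a nonzero compact morphism. In a compactly generated category, the compact morphisms are those factoring through a compact object.

**(C2)** Let u: X→X′ be compact and let N=colim N_a be a filtered colimit. Any map X′→N factors through some N_a after precomposition with u. Any map X′→N_a that vanishes in N vanishes in some N_b after precomposition with u.

**(C3)** A functor between dualizable categories that has a colimit-preserving right adjoint commutes with Ŷ. It therefore preserves compact morphisms. Examples are base change and tensoring with a dualizable object.

**(C4)** The Calkin functor q(X)=cofib(ŶX→X)∈Ind(𝒟) is exact. A morphism or object is compact exactly when q sends it to zero. In particular, fib(1−e) is compact for every compact endomorphism e.

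**Lemma 2.1.** *Let R be artinian and 𝒞 presentable and R-linear. Then i\* is conservative. An object X is compact, or a compact generator, if and only if i\*X is. If 𝒞_k is dualizable, so is 𝒞.*

*Proof.* The R-module R is a finite extension of shifts of k. So the identity of 𝒞 has a finite filtration whose quotients are shifts of i_\*i\*. This gives conservativity, and by adjunction it gives the assertion on compactness. For compact X we have Hom(X,N)⊗_R k=Hom(i\*X,i\*N), which gives the assertion on generators. Finally, i_\* preserves limits and colimits, so the filtration transfers (AB6) from 𝒞_k to 𝒞. ∎

Let ψ: P→P′ be a morphism. To *attach a ψ-cell* to N is to form N→cofib(gψ) for some g: P′→N. A map f: Y→N is *killed by the cells* ψ₁,…,ψ_r if it becomes zero after attaching such cells in turn. The object N is *ψ-null* if gψ=0 for every g: P′→N.

If f is killed by certain cells, so is hf for any h: N→N′, by pushing out the attachments. If f is killed by cells for which N is null, then f=0. Indeed, the first attachment has a retraction, and we use induction.

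**Lemma 2.2.** *Let (ψ_a,u_a) be a set of composable pairs in a dualizable category 𝒟, with every u_a compact. Suppose that only 0 is null for all u_aψ_a. Then every compact morphism f: Y→N is killed by finitely many cells ψ_a.*

*Proof.* Work in Ind(𝒟), where objects of 𝒟 are compact. Put N⁰=N. Obtain Nᵐ⁺¹ from Nᵐ by attaching ψ_a-cells simultaneously along all possible maps. The ind-object N^∞=colim Nᵐ is null for every ψ_a. By (C2), its colimit in 𝒟 is null for every u_aψ_a, and so is zero. By adjunction, ŶN→N→N^∞ is zero. Hence f vanishes in some Nᵐ.

We show by induction on m that a map from an object of 𝒟 to any ind-object N, which vanishes in Nᵐ, is killed by finitely many cells. By induction its image in N¹ is killed by finitely many cells. The object N¹ is a filtered colimit of finite attachments to N. By compactness, the finitely many further attaching maps and the nullhomotopy descend to one of these. ∎

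Call a morphism φ of an R-linear category *generating* if only 0 is null for all φ⊗V with V∈Perf(R). If a generating morphism factors through a compact object, that object is a compact generator.

**Lemma 2.3.** *Let R be artinian, and suppose 𝒞_k has a compact generator G. Then 𝒞 has a generating compact morphism φ. Moreover, φ⊗W is generating for every nonzero W∈Perf(R).*

*Proof.* By Lemma 2.1, 𝒞 is dualizable. Consider all composites vuψ of three compact morphisms between ω₁-compact objects. If N∈𝒞_k is null for all i\*(vuψ), then i_\*N receives no nonzero compact morphism, so N=0. By Lemma 2.2, id_G is killed by finitely many cells i\*(u_jψ_j). Put φ=⊕ψ_j.

Suppose N∈𝒞 is null for all φ⊗V. Then every N⊗V is φ-null. Since k is a filtered colimit of perfect modules, (C2) shows that all shifts of i\*N are null for the i\*(u_jψ_j). Thus every map from G to a shift of i\*N vanishes, and N=0.

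Finally, if N is null for all φ⊗W⊗V, then N⊗W^∨=0. Hence i\*N=0 and N=0. ∎

## 3. The exterior algebra in characteristic zero

Let Λ=Q[ε]/ε², with ε of odd degree d>0, and put w=d+1.

**Theorem 3.1.** *Theorem A holds for R=Λ.*

Fix a Λ-linear 𝒞 whose reduction has a compact generator. Let

κ(Z)=q(i\*Z).

This exact functor commutes with tensoring by perfect Λ-modules. By Lemma 2.1, κ(Z)=0 exactly when Z is compact. Call a morphism *small* if κ sends it to zero. Compact morphisms are small.

If y: Y→Y′ is small, then κY′ is a split subobject of κ(cofib y), with quotient κY[1]. Call two small morphisms *parallel* if there is an isomorphism between their cofibres that matches these subobjects.

Write **f≺y** if f factors through a composite

H₀→H₁→H₂→H₃

of three small morphisms whose middle term is parallel to y. Informally, f factors through an object that is compact up to the error y.

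### 3.1. Two formal properties

**Lemma 3.2 (absorption).** *If y⊕f≺y, then f factors through a compact object.*

*Proof.* Write y: Y→Y′ and f: P→P′, and let h: H₁→H₂ be the middle morphism. The factorization gives small maps α: Y→H₁ and β: H₂→Y′, and maps α₀: P→H₁ and β₀: H₂→P′. They satisfy

βhα=y, β₀hα₀=f, βhα₀=0, β₀hα=0.

Identify cofib h with K=cofib y, and put J=cofib(hα). The pair (α,id) induces p₁: J→cofib h=K. The pair (id,β) induces p₂: J→K. Let X=fib(p₁−p₂).

The object κJ is a split extension of κY[1] by κH₂. The object κK is a split extension of κY[1] by κY′≅κH₂. The map κp₁ is an isomorphism on subobjects, and it is zero on quotients because α is small. The map κp₂ is zero on subobjects because β is small, and it is the identity on quotients. So κ(p₁−p₂) is invertible, and X is compact.

The map P→H₂→J is killed by both p₁ and p₂, so it lifts to X. The map β₀ extends over J. The composite P→X→J→P′ is f. ∎

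**Lemma 3.3.** *If f is killed by the cells ψ₁,…,ψ_r, and ψ_j≺y_j for each j, then f≺y₁⊕⋯⊕y_r.*

*Proof.* Use induction on r; the case r=0 is trivial. Write f: Y→N. Factor ψ₁ through a chain Z₀→Z₁→Z₂→Z₃ witnessing ψ₁≺y₁. The first attaching map gives Z₃→N. Put N′=cofib(Z₀→N).

The first attachment maps to N′ under N. So Y→N′ is killed by ψ₂,…,ψ_r. By induction it factors as

Y→H₀→H₁→H₂→H₃→N′,

where the three maps between the H's are small and H₁→H₂ is parallel to y₂⊕⋯⊕y_r.

Using H₃→N′→Z₀[1], define F(a,b)=fib(H_a→Z_b[1]). This is an extension of H_a by Z_b. We have F(a,0)=H_a×_{N′}N, and F(3,3) is the pushout of F(3,0)←Z₀→Z₃. Therefore f factors as

Y→F(0,0)→F(1,1)→F(2,2)→F(3,3)→N.

After applying κ, the map F(a,a)→F(a+1,a) factors through κZ_a. That object maps to zero in κF(a+1,a+1). So the three middle maps are small.

The square formed by the F(a,b) with a,b∈{1,2} is cartesian. Hence

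cofib(F(1,1)→F(2,2)) ≅ cofib(H₁→H₂)⊕cofib(Z₁→Z₂).

The map from F(2,2) to the first summand factors through H₂. The map to the second restricts to the canonical map on Z₂. Its composite to Z₁[1] factors through H₂→H₃, and so is small. It follows that κF(2,2) maps isomorphically onto κH₂⊕κZ₂. Thus F(1,1)→F(2,2) is parallel to y₁⊕⋯⊕y_r. ∎

### 3.2. The error is controlled by ε

Let S=Λ[s,t], with |s|=0, |t|=w and ∂t=εs. Give S an auxiliary weight grading in which s and t have weight one. Its weight-one part is S₁=cofib(ε: Λ[d]→Λ). Note that i\*(Y⊗S₁)=i\*Y⊕i\*Y[w].

**Lemma 3.4.** *Let ψ: Z→Z′ be compact. There are a factorization Z→N→Z′ of ψ and a map*

D: Y⊗S₁→Y′:=fib(N→Z′)

*such that:*

*(a) the restriction of D to Y=Y⊗s is compact;*

*(b) the map i\*Y[w]→i\*N induced by D on the summand i\*Y⊗t has compact cofibre.*

*Proof.* **Step 1: a projective line over Λ.** The graded S-module Λ=S/(s,t) is perfect. Let 𝒫 be the quotient of the derived category of graded S-modules by the localizing subcategory generated by the weight shifts of Λ. It is symmetric monoidal and compactly generated by the invertible objects O(n). Put Γ=Hom(O,−).

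The reduction of 𝒫 is the same construction for Q[s,t], that is, the projective line with one coordinate in even degree. The usual Čech computation and Lemma 2.1 show that ΓO=Λ, that ΓO(−1)=0, and that every ΓO(n) is perfect.

Since Λ[t/s]→Q is a quasi-isomorphism, inverting s gives a localization

j\*: 𝒞⊗_Λ𝒫→𝒞_Q.

It satisfies j_\*j\*F=colim_r F(r) and j\*(Z⊗O)=i\*Z. The category 𝒞⊗_Λ𝒫 is dualizable, and (C3) applies to j\*, Γ and −⊗O.

**Step 2: a compact map that fixes Z.** Factor ψ into compact morphisms

Z→Z₁→Z₂→Z₃→Z′.

The reduction of Z₂→Z₃ factors through a compact object X. Put

F=(Z₃⊗O)×_{j_\*i\*Z₃} j_\*X.

Then j\*F=X, and Z₂⊗O→Z₃⊗O factors through F.

The map Z₁⊗O→F is compact, and j\*ŶF is the constant ind-object X. By going far enough in the system ŶF, we obtain:

- a compact morphism π: F′→F;
- a lift α: Z₁⊗O→F′ of Z₁⊗O→F;
- a map σ: X→j\*F′ with σ∘j\*(πα)=j\*α.

Factor π into three compact morphisms, and call the first v: F′→F″. The adjoint of σ is a map F→colim_r F′(r). By (C2), its restriction to F″ comes from a compact morphism e: F″→F′(r) with r≥1.

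The maps evα and sʳα agree in the colimit. Restrict α to Z⊗O and increase r. By (C2) we may then assume evα=sʳα.

**Step 3: linearization.** This is a form of Higman's trick. Factor v into compact morphisms

F′=F_r→F_{r−1}→⋯→F₀=F″,

and let α_m: Z⊗O→F_m be the maps induced by α. Put ℋ=⊕_{m=0}^{r−1}F_m(m). Define a compact morphism E: ℋ→ℋ(1) with components

F_m(m)→F_{m−1}(m) for 1≤m<r, and F₀→F_r(r)→F_{r−1}(r).

Here F₀→F_r(r) is e, and the other arrows are transition maps.

The map (sᵐα_m)_m: Z⊗O→ℋ is killed by s−E. It therefore lifts to 𝒢=fib(s−E). Projecting to F₀, we get a factorization

Z⊗O→𝒢→Z₃⊗O

of the given map.

The object j\*𝒢 is compact by (C4). Also q(E)=0, so

q𝒢 ≅ qℋ⊗fib(s: O→O(1)).

Multiplication by s is zero on S/s, and hence on q𝒢. Thus s: 𝒢(−1)→𝒢 is a compact morphism.

**Step 4: global sections.** Put Y=Γ𝒢(−1) and N=Γ𝒢. Multiplication gives Y⊗S₁→N. Its composite to Z₃ is zero because ΓO(−1)=0. Lift it to fib(N→Z₃), and compose with the map to fib(N→Z′). This defines D.

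Since Y→N is compact, q(Y→fib(N→Z₃)) factors through qZ₃[−1]. Since Z₃→Z′ is compact, (a) follows.

The cofibre in (b) is the fibre of 𝒢 at the point ε=t=0. This is the compact object j\*𝒢. ∎

**Proposition 3.5.** *For every compact morphism ψ there is a compact morphism y with the following property. If U,W∈Perf(Λ) and ε: W[d]→W factors through U, then ψ⊗W≺y⊗U.*

*Proof.* Take the data of Lemma 3.4. Factor D|_Y into compact morphisms

Y=Y₀→Y₁→Y₂→Y₃→Y′,

and let y be the map Y₁[1]→Y₂[1]. For 0≤m≤3 put

M_m=(Y⊗S₁)⊔_Y Y_m, L_m=cofib(Y⊗W[d]→Y_m⊗U).

The map D gives compatible maps M_m→Y′. The factorization of ε gives compatible maps L_m→M_m⊗W over Y[w]⊗W. Let λ_m be the composite

L_m→M_m⊗W→Y′⊗W→N⊗W,

and put H_m=cofib λ_m. Since λ₃ passes through Y′⊗W, the map ψ⊗W factors through H₀→H₃.

The map κM₃→κN vanishes on κY₃, so it factors through a map κY[w]→κN. Restriction to the summand κY⊗t of κM₀ shows, by (b), that this last map is invertible. Hence κλ_m is identified, compatibly in m, with the projection κL_m→κ(Y[w]⊗W).

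Consequently the chains κH_m and κ(Y_m⊗U[1]) are isomorphic over κL_m[1]. Both maps in

H_m→L_m[1]←Y_m⊗U[1]

induce isomorphisms on the cofibres of the transition maps. So each H_m→H_{m+1} is small, and H₁→H₂ is parallel to y⊗U. ∎

### 3.3. Perfect modules on which ε has small rank

The first step of the next proof is related to the pole-shifting theorem of control theory and to Calogero–Moser matrices.

**Lemma 3.6.** *For every V∈Perf(Λ) there is a nonzero U∈Perf(Λ) such that multiplication by ε on V⊗U factors through U.*

*Proof.* We may assume V≠0. Let [a,b] be the free Λ-module on e_a,…,e_b, with |e_n|=nw, ∂e_n=εe_{n−1} and e_{a−1}=0. Write ∂=εv. For a≤a′ and b≤b′ there is a *canonical* map [a,b]→[a′,b′]. It sends e_n to e_n, which is read as zero if n<a′.

**Step 1: nested intervals.** Let B=⊕_{l=1}^m[a_l,b_l], where

a₁<⋯<a_m≤b_m<⋯<b₁.

Let x: [a,b]→B have nonzero canonical components. We claim that multiplication by ε on B factors through x.

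Let B₀ be the rational span of the basis. A nonzero degree-zero v-linear map from the span of [a,b] to that of [a′,b′] is a multiple of a canonical map. So a degree-zero endomorphism f of B₀ commuting with v is diagonal, with a scalar on each interval. If also fx=0, then f=0.

By the trace pairing, every degree-zero endomorphism of B₀ therefore has the form xh+vT−Tv, with h of degree zero and T of degree w. Write the identity in this form. Then εh is a closed map B[d]→[a,b], and T is a homotopy between ε and x∘εh. This proves the claim.

Dually, ε factors through any map B→[a,b] with nonzero canonical components.

**Step 2: untwisting.** Put V′=⊕_{e=0}^{w−1}V[e]. Choose a minimal model V′=Λ⊗V₀, with differential εδ. Here V₀ has finite dimension m, and δ has degree −w. Choose c such that δᶜ=0 and V₀ lies in degrees between −cw and cw.

On the two-sided module [−∞,∞] define τe_n=(n+1)e_{n+1}. Then vτ−τv=1. So exp(δτ) conjugates δ+v to v, and gives an isomorphism

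V′⊗_Λ[−∞,∞] ≅ V₀⊗_Q[−∞,∞].

This map and its inverse raise the index n by at most c.

Put M=m+2c and L=4M. Define

I_n=[n,n+L], B_n=⊕_{l=1}^m[n+l,n+L−l], U_n=⊕_{e=0}^{w−1}B_n[e].

Passing to subquotients shows that the canonical map V′⊗I_{n−M}→V′⊗I_{n+M} factors through

V₀⊗I_{n−M+c}→V₀⊗I_{n+M−c}.

This is a direct sum of m canonical maps

I_{n−M+c+n_l}[e_l]→I_{n+M−c+n_l}[e_l], with |n_l|≤c and 0≤e_l<w.

The l-th of them factors through [n+l,n+L−l][e_l]. Hence

(∗) V′⊗I_{n−M}→V′⊗I_{n+M} factors through U_n.

**Step 3.** Take U=U₀⊕U_{2M}, so that V⊗U=V′⊗(B₀⊕B_{2M}), where B₀ now means B_n for n=0. By Step 1, multiplication by ε on B_{2M} factors through I_{−M}→I_M→B_{2M}. On B₀ it factors through B₀→I_M→I_{3M}. Tensor with V′ and apply (∗). The first map then factors through U₀ and the second through U_{2M}. ∎

### 3.4. Proof of Theorem 3.1

Choose a generating compact morphism φ, and write φ=uψ with both factors compact. Take y as in Proposition 3.5 for ψ. By Lemma 2.2, the compact morphism y⊕φ is killed by cells ψ⊗V₁,…,ψ⊗V_r, with r≥1 and each V_j perfect.

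Apply Lemma 3.6 to (V₁⊕⋯⊕V_r)^{⊕r} to obtain U, and put W=U^{⊕r}. Multiplication by ε on each V_j⊗W factors through U. So Proposition 3.5 gives

ψ⊗V_j⊗W ≺ y⊗U.

Lemma 3.3 now gives

(y⊗W)⊕(φ⊗W) ≺ (y⊗U)^{⊕r}=y⊗W.

By Lemma 3.2, φ⊗W factors through a compact object. By Lemma 2.3, that object is a generator. ∎

## 4. Proof of Theorem A

Let R and 𝒞 be as in Theorem A. The next lemma is a variant of Efimov's theorem that compact objects commute with filtered colimits of dualizable categories.

**Lemma 4.1.** *Let Q₀→Q₁→⋯ be commutative R-algebras with colimit k. Then some 𝒞_{Q_n} has a compact generator.*

*Proof.* Write a generating compact morphism as φ=φ₀u₂u₁, with all three factors compact. The map i\*φ₀ factors through a compact object G.

We have G=colim_j G⊗_{Q_j}k. By (C1), there are an index j and a compact morphism π: P→G in 𝒞_{Q_j} such that P⊗_{Q_j}k→G has a section σ. By (C1) and (C2), σπ lifts to a compact morphism P→P⊗_{Q_j}Q_l for some l.

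Its linear extension is a compact endomorphism e of P⊗_{Q_j}Q_l. The base change of e to k is an idempotent with image G. Thus X=fib(1−e) is compact, and i\*φ₀ factors through X⊗_{Q_l}k.

Use compactness of X, and apply (C2) to u₂ and then to u₁. This shows that φ⊗_R Q_n factors through X⊗_{Q_l}Q_n for some n. An object right orthogonal to X⊗_{Q_l}Q_n is null for all φ⊗V when regarded as an object of 𝒞. So it is zero. ∎

**Lemma 4.2.** *Let R be strict artinian and char k=p>0. There is a sequence of artinian commutative R-algebras Q_j, each perfect as an R-module, such that the connectivity of Q_j→k tends to infinity.*

*Proof.* Choose a commutative dg model of R that is degreewise free over Z. Its reduction modulo p is a commutative dg F_p-algebra Q₀. As an R-module, Q₀ is the cone of p, so it is perfect.

Given Q_j, choose a cycle z in the kernel of Q_j→k that represents a nonzero class of lowest degree n. If there is none, keep the sequence constant. Otherwise adjoin x of degree n+1 with ∂x=z. Impose x²=0 if x is odd, and xᵖ=0 if x is even. The latter is legitimate because ∂(xᵖ)=0.

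The resulting algebra Q_{j+1} is finite semifree over Q_j. Homology below degree n is unchanged, and H_n is divided by the submodule generated by [z]. Each H_n has finite length, so finitely many steps clear any given degree. ∎

*Proof of Theorem A when char k>0.* By Lemmas 4.1 and 4.2, 𝒞_Q has a compact generator X for some nonzero Q that is perfect over R. Restriction 𝒞_Q→𝒞 has right adjoint −⊗_R Q^∨. This right adjoint preserves colimits, and it is conservative by Lemma 2.1. So X is a compact generator of 𝒞. ∎

*Proof of Theorem A when char k=0.* Choose a coefficient field, and a commutative dg model of R whose degree-zero part is noetherian and local. Let R=Q₀⊂Q₁⊂⋯ be an acyclic closure of k. That is, adjoin exterior and polynomial variables one at a time, killing minimal sets of generators of homology in order of degree.

We use Gulliksen's minimality theorem [Av, Theorem 6.3.4]: the differential of an acyclic closure of k vanishes after applying −⊗_R k.

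By Lemma 4.1, some 𝒞_{Q_n} has a compact generator. It remains to descend this property along each step T→T′=T[x], where ∂x=z.

Suppose z is even. By minimality, T[z⁻¹]⊗_R k=0. Hence T[z⁻¹]=0, and [z] is nilpotent. As a T-module, T′ is the cone of z. So T′ is perfect and −⊗_T T′^∨ is conservative. A compact generator descends by restriction, as above.

Suppose z is odd. It defines a map Λ=Q[ε]/ε²→T, and T′≃T⊗_Λ Q. Apply Theorem 3.1 to the Λ-linear category 𝒞_T. ∎

## 5. Proof of Theorem B(1)

We use two standard facts about connective E∞-rings.

**(P)** For a pullback square with maps surjective on π₀, almost connective modules over the pullback are the same as compatible systems of almost connective modules [SAG, Theorem 16.2.0.2].

**(N)** Almost connective T-modules are the same as compatible systems of almost connective τ_{≤n}T-modules. If π₀T is artinian local with residue field k, then −⊗_T k is conservative on them.

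### 5.1. Reduction to finding one object

The argument in this subsection follows [SAG, §16.6]. A deformation 𝒞 over a strict artinian ring R has a compact generator P by Theorem A. The algebra End(P) is almost connective, because its reduction is. For a connective R-algebra T, call Z∈𝒞_T *almost connective* if Hom(P,Z) is.

Write C(T) for the category of compact objects of 𝒞_T. Apply (P) to End(P)-modules and use Lemma 2.1. For every pullback square of artinian R-algebras with maps surjective on π₀, this gives

(1) C(T) ≃ C(T₀)×_{C(T₀₁)}C(T₁).

Hence functors between the compact objects of two deformations over R are the same as compatible systems of functors over the R_i. Such a functor is an equivalence if its reduction is. So the map in Theorem B(1) is an inclusion of connected components.

Now take compatible deformations 𝒞_i over R_i, for i∈{0,1,01}, and put 𝒟=lim 𝒞_i. It suffices to find X∈𝒟 whose image in D(A) is a compact generator. Its components X_i are then compact generators. By (P), End(X)⊗_R R_i=End(X_i). So the category of End(X)-modules is the required deformation over R.

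### 5.2. Lifting along Postnikov towers

Let G=A∈D(A). Let T be a connective commutative R-algebra with π₀T=k and finite-dimensional homotopy groups. Put T_i=T⊗_R R_i. Then T=T₀×_{T₀₁}T₁ and π₀T_i=k.

Let 𝒳_n be the space of compatible lifts of G to compact objects of the categories 𝒞_i⊗_{R_i}τ_{≤n}T_i. The space 𝒳₀ is a point. Postnikov stages are functorially square-zero extensions [HA, §7.4.1], so

τ_{≤n}T_i=τ_{≤n−1}T_i×_{k⊕(π_nT_i)[n+1]}k.

By (1), lifts of G over k⊕J are automorphisms of the trivial lift over k⊕J[1]. They therefore form the space Map(G,G⊗J[1]), naturally in J. Applying (1) again and taking the limit over i gives a fibre sequence

𝒳_n→𝒳_{n−1}→Map(G,G⊗I_n[n+2]),

where I_n=fib(π_nT₀⊕π_nT₁→π_nT₀₁). The complex I_n has homotopy only in degrees 0 and −1. We draw two conclusions.

**(a)** If π_mT=0 for 0<m≤n, then I_n=0 by the Mayer–Vietoris sequence. So 𝒳_n≃𝒳_{n−1}.

**(b)** If Hᵐ(A)=0 for m>n, then the base of the fibre sequence is connected. So every point of 𝒳_{n−1} lifts.

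### 5.3. Positive characteristic

Choose n with Hᵐ(A)=0 for m>n. By Lemma 4.2, choose T perfect over R, with π₀T=k and π_mT=0 for 0<m≤n. The T_i are truncated. So (a) and (b) give compatible compact lifts G_i∈𝒞_i⊗_{R_i}T_i.

Forget the T-action to obtain X∈𝒟. Its image G′ in D(A) underlies a compact module over A⊗_k T̄, where T̄=T⊗_R k is finite-dimensional. Hence G′ is compact in D(A). Also G=G′⊗_{T̄}k lies in the localizing subcategory generated by G′. So G′ is a compact generator. ∎

### 5.4. Under condition (T)

Take T=k, and write k_i=k⊗_R R_i. By (a), every 𝒳_n is contractible. By (N), we obtain compatible almost connective lifts G_i∈𝒞_i⊗_{R_i}k_i whose base changes to all τ_{≤n}k_i are compact.

**The objects G_i are compact.** Let E be the endomorphism algebra of a compact generator of 𝒞_i. Put B=E⊗_{R_i}k_i, and regard G_i as a B-module.

Condition (T) is Morita invariant, so it holds for E⊗_{R_i}k. It then holds for E, because R_i is a finite extension of shifts of k. It holds for B because

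M⊗_B N=(M⊗_E N)⊗_{k_i⊗_{R_i}k_i}k_i.

For almost connective N, the module Hom_B(G_i,N) is the limit of the corresponding Hom modules over the τ_{≤n}k_i. These form a compatible system of almost connective modules. By (N), Hom_B(G_i,N) is almost connective and commutes with base change to k. Therefore

G_i⊗_B Hom_B(G_i,B)→Hom_B(G_i,G_i)

is a map of almost connective k_i-modules that becomes invertible over k. By (N) it is invertible. So G_i is compact.

**They generate the almost connective objects.** The system G_•=(G_i) is a compact object of 𝒟_k=lim(𝒞_i⊗_{R_i}k_i). Suppose Z∈𝒟_k has almost connective components. By (P),

Hom(G_•,Z)⊗_k k_i=Hom(G_i,Z_i).

Hence Hom(G_•,Z)=Hom(G,Z_i⊗_{k_i}k). In particular, End(G_•)=A. The counit

Hom(G_•,Z)⊗_A G_•→Z

has almost connective components by (T). Each component becomes invertible over k. So the counit is invertible, and Z lies in the localizing subcategory generated by G_•.

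**Conclusion.** Let M∈𝒟 be the object underlying G_•. Let 𝒞⊂𝒟 be the localizing subcategory generated by M. Then 𝒞_k⊂𝒟_k contains G_• and is generated by M⊗_R k.

The object M⊗_R k has almost connective components. So G_• is a compact generator of 𝒞_k. By Theorem A, 𝒞 has a compact generator X. The objects X⊗_R k and G_• generate the same thick subcategory. Hence the image of X in D(A) is a compact generator. ∎

## 6. Proof of Theorem B(2)

Let R be as in the statement, with augmentation ideal 𝔪. A *curved deformation* is a strictly unital curved R-linear A∞-structure (μ_n)_{n≥0} on A⊗R that reduces to the given structure on A.

A *twisted complex* is a finite sum of shifts of A⊗R with a connection δ that reduces modulo 𝔪 to a strictly triangular Maurer–Cartan element. Its curvature is the finite sum Σμ_n(δ,…,δ). Uncurved twisted complexes form an A∞-category; see [LV2, §2].

Their Hom complexes have the form V⊗R, with a differential lifting that of a complex V with almost connective homology. By homological perturbation, they are homotopy equivalent to semifree modules H(V)⊗R. So their ordinary and derived base changes agree.

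We use induction on dim R. Choose a one-dimensional dg ideal I⊂𝔪 with 𝔪I=0. Let R̃=R⊕I[1] be the cone of I→R, which is a dg algebra quasi-isomorphic to R/I. Put D=k⊕I[1]. Then

R=R̃×_D k.

Write σ: I→I[1] for the suspension.

By induction there is an uncurved twisted complex over R/I whose reduction generates. Lift its connection to R. The curvature c has coefficients in I and is closed. Subtracting σc from the connection gives an uncurved twisted complex X̃ over R̃.

Over D the deformation is trivial. By Lemma 2.1, X̃⊗_{R̃}D defines a compact generator of the derived category of A⊗D. Its endomorphism algebra there is End(X̃)⊗_{R̃}D, as one checks after reduction. Thus End(X̃)-modules and D(A) form a compatible system of deformations for the square above.

By Theorem B(1) and Theorem A, this system has a compatible compact generator. In other words, there is a compact generator Y of End(X̃)-modules whose base change to D is the trivial lift of its reduction Y₀.

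Replace Y by Y⊕Y[1]. By Thomason's theorem [Th], an object with zero class in K₀ belongs to every dense triangulated subcategory. So Y is now a finite twisted complex on X̃, and hence an uncurved twisted complex over R̃.

Write its connection as δ−σc′, with δ defined over R. Then c′ is the curvature of δ. Up to sign, the class of the lift Y⊗_{R̃}D in Ext¹(Y₀,Y₀⊗I[1]) is [c′]. This lift is trivial, so c′=μ₁(b) for some b with coefficients in I. The connection δ−b over R is uncurved, and its reduction Y₀ generates. ∎

## 7. Proof of Theorem C

We use cohomological degrees. Let ε have degree zero, with ε²=0. On A[ε], keep the multiplication and set

dx=εy, dy=0, curvature εx.

This is a curved dg algebra, since d(εx)=0 and d²=0=[εx,−].

Take an uncurved twisted complex on a finite-dimensional graded space V. Its connection has the form δ=D+ηx+ty, where D,η,t∈End(V)[ε] have degrees 1, −1 and −2. The equation εx+dδ+δ²=0 says

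D²=0, Dη+ηD=−ε, Dt−tD=εη.

Let H be the cohomology of (V,D mod ε). The operators η and t act on H. So does the Bockstein β, defined by Dṽ=εβv for a lift ṽ of a cycle v. The equations give

βη+ηβ=−1, βt−tβ=η.

Hence β²t−tβ²=−1. Taking ordinary traces gives dim H=0, since char k=0.

Let X₀ be the reduction of the twisted complex. Then H is the cohomology of X₀⊗_A k. Since A is a finite extension of shifts of k, it follows that X₀≃0. So the conclusion of Theorem B(2) fails: no nonzero object lifts at all.

Section 6 deduces B(2) from B(1) using only Theorem A and the fact that A is bounded above. So the conclusion of B(1) fails as well. ∎

In characteristic p the same computation only shows that p divides dim H, in agreement with Theorem B.
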